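# Zagier's polylogarithm conjecture and Goncharov's depth conjecture for number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Zagier's conjecture for every number field $F$ and every $n\ge2$: up to an elementary factor, $\zeta_F(n)$ is a determinant of classical $n$-logarithms with arguments in $F$. We also prove Goncharov's freeness and depth conjectures for mixed Tate motives over $F$, in all weights and depths. The new ingredient is an independence theorem for the multiplicative structures of $x$ and $1-x$, proved by the circle method.

## 1. Introduction

### 1.1. Results

Let $F$ be a number field of degree $d$ and discriminant $D_F$. Put $F^\flat=F\setminus\{0,1\}$ and $V=F^\times\otimes\mathbb Q$. Let $\Sigma$ consist of one embedding $F\to\mathbb C$ for each archimedean place. For $n\geq2$, let $\Sigma_n=\Sigma$ if $n$ is odd, and let $\Sigma_n$ be the set of non-real members of $\Sigma$ if $n$ is even. Put $d_n=|\Sigma_n|$.

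The single-valued polylogarithm is
$$P_n(z)=\mathfrak R_n\Big(\sum_{j=0}^{n-1}\frac{2^j\mathsf B_j}{j!}\log^j|z|\,\mathrm{Li}_{n-j}(z)\Big).$$
Here the $\mathsf B_j$ are the Bernoulli numbers, and $\mathfrak R_n$ is the real part for odd $n$ and the imaginary part for even $n$. Define $P_n^F:\mathbb Q[F^\flat]\to\mathbb R^{\Sigma_n}$ by $[x]\mapsto(P_n(\sigma x))_\sigma$.

Following Zagier [Z], define spaces $B_n=\mathbb Q[F^\flat]/\mathcal R_n$ inductively, writing $\{x\}_n$ for the class of $[x]$. Put
$$\delta_2[x]=x\wedge(1-x)\in\Lambda^2V,\qquad \delta_n[x]=\{x\}_{n-1}\otimes x\in B_{n-1}\otimes V\quad(n\ge3),$$
and set $\mathcal A_n=\ker\delta_n$ and $\mathcal R_n=\mathcal A_n\cap\ker P_n^F$. Beilinson–Deligne [BD] and de Jeu [dJ] constructed an injection $\mathcal A_n/\mathcal R_n\to K_{2n-1}(F)_{\mathbb Q}$ compatible with regulators. Zagier's conjecture asserts that it is surjective.

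**Theorem A.** *For every number field $F$ and every $n\ge2$, we have $\mathcal A_n/\mathcal R_n\cong K_{2n-1}(F)_{\mathbb Q}$. If $\xi_1,\dots,\xi_{d_n}\in\mathcal A_n$ represent a basis, then*
$$\zeta_F(n)=q\,\frac{\pi^{n(d-d_n)}}{\sqrt{|D_F|}}\,\det\big(P_n^F(\xi_1),\dots,P_n^F(\xi_{d_n})\big)\qquad\text{with }q\in\mathbb Q^\times .$$

Let $\mathcal H$ be the graded Hopf algebra of mixed Tate motives over $F$, and put $\overline{\mathcal H}=\mathcal H/\mathcal H_1\mathcal H$. The depth filtration $\mathcal D_r\overline{\mathcal H}$ is spanned by $1$ and the motivic multiple polylogarithms of depth at most $r$ with arguments in $F^\times$. Put $B=\bigoplus_{n\ge2}B_n$.

**Theorem B.** *Let $F$ be a number field.*

1. *The classical motivic polylogarithms span the primitive elements of $\overline{\mathcal H}$, and identify this space with $B$.*
2. *The Hopf algebra $\overline{\mathcal H}$ is isomorphic to the shuffle algebra on $B$, and its depth filtration equals its coradical filtration.*
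3. *The polylogarithmic complex*
$$B_n\to B_{n-1}\otimes V\to\dots\to B_2\otimes\Lambda^{n-2}V\to\Lambda^nV,$$
*placed in degrees $1,\dots,n$, has cohomology $K_{2n-1}(F)_{\mathbb Q}$ in degree $1$ and is exact elsewhere.*

Parts 1 and 2 are Goncharov's freeness conjecture [G1] and depth conjecture [G2, Conjecture 7.6] for number fields.

### 1.2. Previous results and scope

Zagier's conjecture was known for $n=2$ (Zagier, Bloch, Suslin), for $n=3$ (Goncharov [G1]) and for $n=4$ (Goncharov–Rudenko [GR]). For $n\geq5$ it was known in special cases, such as cyclotomic fields; see [Du]. Kupers, Rudenko and Sierra [KRS] recently proved that *multiple* polylogarithms span $\mathcal H$, and deduced a formula for $\zeta_F(n)$ in terms of them. They note that Zagier's conjecture would follow from the depth conjecture. We do not use their results, and Theorem B gives another proof of their spanning theorem.

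Partial results on the depth conjecture include weight four [Gan, GR], the bound $\lfloor n/2\rfloor$ for the depth in weight $n$ [Ru], and weight six in depth three [MR, Ch]. Over quadratically closed fields, [CGRR] reduces the conjecture to its statement about primitive elements. Our starting point is the work of Charlton, Radchenko and Rudenko [CRR], who determine the depth-graded structure of polylogarithms on a torus. Part 1 of Theorem B is the arithmetic counterpart of their description of primitive elements in [CRR, §5.7].

We use rational coefficients and Zagier's definition of $\mathcal R_n$ for number fields. We do not prove Goncharov's further conjecture that $\mathcal R_n$ is generated by specializations of functional equations. Nor do we treat fields other than number fields.

### 1.3. The independence theorem

Put $V_{\mathbb R}=V\otimes\mathbb R$, $F_\infty=F\otimes\mathbb R$ and $G=F_\infty^\times$. Define $\operatorname{Log}:G\to\mathbb R^\Sigma$ by $x\mapsto(\log|\sigma x|)_\sigma$. A *polynomial* on a real vector space $W$ is a finite sum of functions $w\mapsto\mu(w^{\otimes j})$, where $\mu$ is any linear functional on $W^{\otimes j}$. No growth or finite-rank condition is imposed.

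**Theorem C.** *Let $U\subset\{x\in G:1-x\in G\}$ be open, and let $g_1,\dots,g_t:U\to\mathbb R$ be continuous. Suppose that the functions*
$$g_j(x)\,M\big(\operatorname{Log}x,\operatorname{Log}(1-x)\big),\qquad 1\le j\le t,\quad M\text{ a monomial},$$
*are linearly independent over $\mathbb R$. Let $T_1(x,y),\dots,T_t(x,y)$ be polynomials on $V_{\mathbb R}\times V_{\mathbb R}$ of degree at most one in $y$. If*
$$\sum_jg_j(x)\,T_j(x,1-x)=0\qquad\text{for all }x\in F\cap U,$$
*then $T_1=\dots=T_t=0$.*

The idea is to study solutions of $a+b=c$ in which $a,b,c$ are products of many primes. We show that these solutions can be weighted so that any $2n$ of the prime factors are almost independent. A polynomial of degree $n$ is a sum of functions of $n$ prime factors each. Its mean square over the solutions is therefore close to its mean square over all choices of primes, however large its coefficients are.

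Theorem C is in the spirit of Erdős's characterization of the logarithm among additive functions [Er]. The use of an $L^2$ estimate to prove exact vanishing recalls Garland's method [Gar]. Zagier [Z] used the abundance of solutions of $S$-unit equations to produce elements of $\mathcal A_n$, although counting alone does not show that their regulators are nonzero. Smooth solutions of $a+b=c$ over $\mathbb Z$ were counted with the circle method by Lagarias–Soundararajan and by Harper [Ha].

Section 2 states the counting theorem we need. Section 3 deduces Theorem C, and Section 4 deduces Theorems A and B. Section 5 proves the counting theorem.

## 2. The counting theorem

Let $\mathcal O$ be the ring of integers of $F$. Write $\mathrm N$ for the absolute norm, both on ideals and on $F_\infty$. Let $dx$ be the Haar measure on $F_\infty$ giving $\mathcal O$ covolume $1$, and put $d^\times x=dx/\mathrm Nx$.

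Call $\mathbf c\in(F^\times)^3$ *soluble* if, for every prime $\mathfrak p$, the equation $c_1r_1+c_2r_2+c_3r_3=0$ has a solution with all $r_i\in\mathcal O_{\mathfrak p}^\times$.

**Proposition 1.** *For each $m\ge1$ there is $k>m$ with the following property. Let $S=S_1\sqcup S_2\sqcup S_3$ with $|S_i|=k$. For $s\in S$, let $w_s\in C_c^\infty(G)$ be a probability density with respect to $d^\times y$. Assume that the sets $\mathrm N(\operatorname{supp}w_s)$ are pairwise disjoint.*

*Then for all large $X$ there are independent random variables $\varpi_s$, with values in the finite sets $\mathcal O\cap X\operatorname{supp}w_s$, such that the following holds. Put $H=X^k$, $A_i=\prod_{s\in S_i}\varpi_s$ and $A=(A_1,A_2,A_3)$. For each fixed soluble $\mathbf c\in\mathcal O^3$ there is $\mathfrak S(\mathbf c)>0$ such that, for each fixed continuous $\Phi:G^3\to\mathbb C$,*
$$H^d\,\mathbb E\big[1_{c_1A_1+c_2A_2+c_3A_3=0}\,\Phi(A/H)\,\big|\,\varpi_I\big]=\mathfrak S(\mathbf c)\,\mathfrak J+o(1)\tag{1}$$
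*as $X\to\infty$. The error is uniform over all $I\subset S$ with $|I|\le m$ and **all** possible values of $\varpi_I=(\varpi_s)_{s\in I}$. Here*
$$\mathfrak J=\iint_{z_1+z_2+z_3=0}\Phi\Big(\frac{z_1}{c_1},\frac{z_2}{c_2},\frac{z_3}{c_3}\Big)\prod_{i=1}^3h_i\Big(\frac{z_i}{c_i}\Big)\frac{dz_1\,dz_2}{\mathrm N(z_1z_2z_3)}.\tag{2}$$
*The function $h_i$ is the $d^\times y$-density of $\prod_{s\in S_i}y_s$, where $y_s=\varpi_s/X$ for $s\in I$, and the other $y_s$ are independent with densities $w_s$.*

## 3. Proof of Theorem C

Suppose that $T_1\ne0$. Choose $n\ge1$ bounding the degrees of all the $T_j$.

**Step 1: a finite test set.** Let $\Pi$ be a finite set of primes of $F$ containing those above $2$, and let $\Lambda$ be the group of $\Pi$-units. Take $\Pi$ so large that the top homogeneous part of $T_1$ is nonzero on $\Lambda_{\mathbb R}^2$, where $\Lambda_{\mathbb R}=\Lambda\otimes\mathbb R$. Then every translate of $T_1$ has nonzero restriction to $\Lambda_{\mathbb R}^2$.

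Call $(u,v)\in\Lambda^2$ *admissible* if $(u,v,-1)$ is soluble. We claim that a polynomial $T(u,v)$ on $\Lambda_{\mathbb R}^2$, of degree at most one in $v$, is zero if it vanishes on all admissible pairs.

For $\Pi'\subset\Pi$, consider the rational subspace of $\Lambda_{\mathbb R}^2$ given by
$$\operatorname{ord}_{\mathfrak p}v=\operatorname{ord}_{\mathfrak p}u\quad(\mathfrak p\in\Pi'),\qquad\operatorname{ord}_{\mathfrak p}v=0\quad(\mathfrak p\in\Pi\setminus\Pi').$$
The conditions $\operatorname{ord}_{\mathfrak p}u<0$ on $\Pi'$ and $\operatorname{ord}_{\mathfrak p}u>0$ on $\Pi\setminus\Pi'$ define a nonempty open cone in it. Every pair of $\Lambda^2$ in this cone is admissible. Indeed, $(1-u)/v$ is a unit at each $\mathfrak p\in\Pi$, and all other residue fields have more than two elements. These pairs are Zariski dense in the subspace, so $T$ vanishes on it.

Now fix $u$ with $\operatorname{ord}_{\mathfrak p}u\ne0$ for all $\mathfrak p\in\Pi$. Varying $\Pi'$, we see that $T(u,\cdot)$ vanishes on the preimage in $\Lambda_{\mathbb R}$ of the vertices of a nondegenerate box in $\mathbb R^\Pi$. As it is affine, it is zero. This proves the claim.

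Polynomials of degree at most $n$ on $\Lambda_{\mathbb R}^2$ form a finite-dimensional space. For these, the claim therefore holds with some finite set $\Omega$ of admissible pairs. We will reach a contradiction by finding $x_0,y_0\in F^\times$ with
$$T_1(ux_0,vy_0)=0\qquad\text{for all }(u,v)\in\Omega.\tag{3}$$

**Step 2: removing the logarithms.** Choose distinct rational primes $\ell_1,\ell_2$ prime to $\Pi$, and put $\Gamma_i=\mathcal O^\times\ell_i^{\mathbb Z}$. By the unit theorem, $\Gamma_i$ is discrete and cocompact in $G$. Moreover, the linear map $\operatorname{Log}:V_{\mathbb R}\to\mathbb R^\Sigma$ restricts to an isomorphism on $\Gamma_i\otimes\mathbb R$. The splittings $V_{\mathbb R}=(\Gamma_i\otimes\mathbb R)\oplus\ker\operatorname{Log}$ give finite expansions
$$T_j(x,y)=\sum_MM(\operatorname{Log}x,\operatorname{Log}y)\,T_{j,M}(x,y).\tag{4}$$
Each $T_{j,M}$ has degree at most $n$ and is invariant under translation by $\Gamma_1\times\Gamma_2$.

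Write $\alpha=(j,M)$ and $g_\alpha(x)=g_j(x)M(\operatorname{Log}x,\operatorname{Log}(1-x))$. Then
$$\sum_\alpha g_\alpha(x)T_\alpha(x,1-x)=0\qquad(x\in F\cap U).\tag{5}$$
The finitely many $g_\alpha$ are linearly independent. Hence there are real $\phi_\alpha\in C_c(U)$ with $\int\phi_\alpha g_\beta\,dx=\delta_{\alpha\beta}$. Let $K\subset U$ be a compact set containing their supports.

**Step 3: weights on solutions.** Take $k$ from Proposition 1 with $m=2n$. For $i=1,2$ and $s\in S_i$, choose $w_s$ so that $\sum_{\gamma\in\Gamma_i}w_s(\gamma y)$ is constant. To obtain such a density, divide a sufficiently wide bump function by its periodization and normalize. Choose $w_s$ arbitrarily for $s\in S_3$. Dilate the $w_s$ by positive real numbers to make the sets $\mathrm N(\operatorname{supp}w_s)$ disjoint. Put $K_i=\prod_{s\in S_i}\operatorname{supp}w_s\subset G$.

For $(u,v)\in\Omega$, $\gamma\in\Gamma_1\times\Gamma_2$ and $Y\in G^3$, put
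$$x_\gamma(Y)=\gamma_1uY_1/Y_3,\qquad y_\gamma(Y)=\gamma_2vY_2/Y_3.$$
Call $\gamma$ *relevant* if $x_\gamma(Y)\in K$ and $y_\gamma(Y)\in1-K$ for some $Y\in K_1\times K_2\times K_3$. Only finitely many $\gamma$ are relevant. Dilate the $w_s$ with $s\in S_3$ by a large common factor. Then, for every $(u,v)\in\Omega$, each relevant $\gamma$ has $\mathrm N\gamma_1,\mathrm N\gamma_2>1$. Thus $\gamma_i$ is a unit times a positive power of $\ell_i$. Apply Proposition 1 to these densities.

Fix $(u,v)\in\Omega$ and an integer $c_0>0$ with $c_0u,c_0v\in\mathcal O$. For relevant $\gamma$, the triple $\mathbf c_\gamma=c_0(\gamma_1u,\gamma_2v,-1)$ is integral. It is soluble away from $\ell_1\ell_2$ by admissibility. It is soluble at primes dividing $\ell_1\ell_2$ because one of $\gamma_1u,\gamma_2v$ is a unit there and the other has positive valuation.

For continuous $\phi$ supported in $K$, put
$$\Phi_\gamma(Y)=\phi(x_\gamma(Y))\,\mathrm N\big(x_\gamma(Y)y_\gamma(Y)Y_3\big).$$
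Define the random variable
$$W_\phi=\operatorname{vol}(G/\Gamma_1)\operatorname{vol}(G/\Gamma_2)\sum_{\gamma\text{ relevant}}\frac{(c_0H)^d}{\mathfrak S(\mathbf c_\gamma)}\,1_{x_\gamma(A)+y_\gamma(A)=1}\,\Phi_\gamma(A/H).$$
Substitute $(z_1,z_2,z_3)=c_0z\,(x,1-x,-1)$ in (2). The integral attached to $\mathbf c_\gamma$ and $\Phi_\gamma$ becomes
$$c_0^{-d}\iint\phi(x)\,h_1\Big(\frac{zx}{\gamma_1u}\Big)h_2\Big(\frac{z(1-x)}{\gamma_2v}\Big)h_3(z)\,d^\times z\,dx.$$
This expression vanishes for irrelevant $\gamma$, so we may sum it over all $\gamma$. Since $k>m$, each $S_i$ contains an index outside $I$. Hence $\sum_{\gamma\in\Gamma_i}h_i(y/\gamma)=\operatorname{vol}(G/\Gamma_i)^{-1}$ for $i=1,2$. Proposition 1 now gives
$$\mathbb E[W_\phi\mid\varpi_I]=\int\phi\,dx+o(1),\tag{6}$$
uniformly for $|I|\le2n$ and all values of $\varpi_I$.

**Step 4: the mean square.** Let $\mathcal F$ be the space of real random variables that are sums of functions of at most $n$ of the $\varpi_s$. Every $\tau\in\mathcal F$ has an orthogonal decomposition $\tau=\sum_{|I|\le n}\tau_I$, where $\tau_I$ depends only on $\varpi_I$. This is Hoeffding's decomposition: split each factor of $\bigotimes_sL^2(\varpi_s)$ into the constants and their orthogonal complement.

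For $\tau,\tau'\in\mathcal F$, condition on $\varpi_{I\cup J}$ and use (6) to get
$$\mathbb E[W_\phi\tau_I\tau'_J]=\Big(\int\phi\Big)\mathbb E[\tau_I\tau'_J]+o(1)\|\tau_I\|_2\|\tau'_J\|_2.$$
The number of pairs $(I,J)$ does not depend on $X$. Therefore
$$\mathbb E[W_\phi\tau\tau']=\Big(\int\phi\Big)\mathbb E[\tau\tau']+o(1)\|\tau\|_2\|\tau'\|_2,\tag{7}$$
where $o(1)$ is uniform in $\tau$ and $\tau'$.

Put $\tau_\alpha=T_\alpha(uA_1/A_3,vA_2/A_3)$. Multilinear expansion shows that $\tau_\alpha\in\mathcal F$. By invariance, $\tau_\alpha=T_\alpha(x_\gamma(A),y_\gamma(A))$ for every $\gamma$. So (5) gives $\sum_\beta W_{\phi_\alpha g_\beta}\tau_\beta=0$ identically. By (7),
$$0=\sum_{\alpha,\beta}\mathbb E[W_{\phi_\alpha g_\beta}\tau_\alpha\tau_\beta]=(1+o(1))\sum_\alpha\|\tau_\alpha\|_2^2.$$
For large $X$, all the $\tau_\alpha$ therefore vanish, simultaneously for all $(u,v)\in\Omega$. Take any outcome and put $x_0=A_1/A_3$ and $y_0=A_2/A_3$. Then (4) gives (3), the required contradiction. ∎

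## 4. Proofs of Theorems A and B

### 4.1. Standard facts

Let $\mathcal L=\mathcal H_+/\mathcal H_+^2$ be the motivic Lie coalgebra, with cobracket $\delta$. We use the following results; [Du] is a survey.

**(M1)** [Le, DG] We have $\mathcal L_1=V$. For $n\ge2$, the weight $n$ part of the complex $\Lambda^\bullet\mathcal L$ has cohomology only in degree one, where it is $\ker(\delta|\mathcal L_n)=K_{2n-1}(F)_{\mathbb Q}$.

**(M2)** [DG, G3] For $a_i\in F$ there are motivic iterated integrals $\mathrm I(a_0;a_1,\dots,a_n;a_{n+1})\in\mathcal H_n$. We call $a_1,\dots,a_n$ their *letters*. They satisfy the shuffle and path composition relations, and vanish if $a_0=a_{n+1}$ and $n>0$. They are invariant under scaling if $a_0\ne a_1$ and $a_n\ne a_{n+1}$. Their coproduct is
$$\sum_{0=i_0<\dots<i_{j+1}=n+1}\mathrm I(a_0;a_{i_1},\dots,a_{i_j};a_{n+1})\otimes\prod_{p=0}^j\mathrm I(a_{i_p};a_{i_p+1},\dots,a_{i_{p+1}-1};a_{i_{p+1}}).\tag{8}$$
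Write $0^j$ for a string of $j$ zeros. The motivic multiple polylogarithms are
$$\mathrm{Li}^{\mathcal M}_{n_1,\dots,n_r}(x_1,\dots,x_r)=(-1)^r\,\mathrm I(0;z_1,0^{n_1-1},\dots,z_r,0^{n_r-1};1),\qquad z_i=(x_i\cdots x_r)^{-1}.$$
In $\mathcal L$ we have $\delta\mathrm{Li}^{\mathcal M}_2(x)=x\wedge(1-x)$ and $\delta\mathrm{Li}^{\mathcal M}_n(x)=\mathrm{Li}^{\mathcal M}_{n-1}(x)\wedge x$ for $n\geq3$.

**(M3)** [BD, DG, Bu] For $n\geq 2$, the real period of the Hodge realization gives a $\mathbb Q$-linear map $p_n:\mathcal L_n\to\mathbb R^{\Sigma_n}$ with $p_n(\mathrm{Li}^{\mathcal M}_n(x))=P_n^F([x])$. Its restriction to $K_{2n-1}(F)_{\mathbb Q}$ is a nonzero rational multiple of Borel's regulator, normalized as in [Du, §1.4].

**(M4)** [Bo] This regulator induces an isomorphism $K_{2n-1}(F)\otimes\mathbb R\cong\mathbb R^{\Sigma_n}$. Its determinant on a rational basis lies in $\mathbb Q^\times\sqrt{|D_F|}\,\pi^{-n(d-d_n)}\zeta_F(n)$.

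**Lemma 2.** *On a small ball $U\subset F_\infty$ about $1/2$, the functions $\log|\sigma x|$ and $\log|1-\sigma x|$ for $\sigma\in\Sigma$, together with $P_j(\sigma x)$ for $j\ge2$ and $\sigma\in\Sigma_j$, are algebraically independent.*

*Proof.* The germs $\log z,\mathrm{Li}_1(z),\mathrm{Li}_2(z),\dots$ are algebraically independent over $\mathbb C$, as they are the iterated integrals of distinct Lyndon words [MPH]. The space $F_\infty$ is a real form of $F\otimes\mathbb C=\mathbb C^d$. Hence the functions $\log(\sigma x)$ and $\mathrm{Li}_j(\sigma x)$, with $\sigma$ ranging over all $d$ embeddings, are algebraically independent on $U$. We have
$$2\log|\sigma x|=\log\sigma x+\log\bar\sigma x,\qquad -2\log|1-\sigma x|=\mathrm{Li}_1(\sigma x)+\mathrm{Li}_1(\bar\sigma x).$$
Also, $P_j(\sigma x)$ is a nonzero multiple of $\mathrm{Li}_j(\sigma x)-(-1)^j\mathrm{Li}_j(\bar\sigma x)$ plus a polynomial in generators of lower weight. This leading term is nonzero for $\sigma\in\Sigma_j$. The listed functions are thus part of a triangular change of generators. ∎

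### 4.2. Primitive elements

For $n\ge2$, put
$$C_n=\{\xi\in\mathcal L_n:\delta\xi\in\mathcal L_{n-1}\wedge\mathcal L_1\}.$$
This is the kernel in weight $n$ of the cobracket of $\overline{\mathcal L}=\mathcal L/\mathcal L_1$. It contains every $\mathrm{Li}^{\mathcal M}_n(x)$.

**Proposition 3.** *For every $N\ge2$, the map*
$$\mathbb Q[F^\flat]\to\bigoplus_{n=2}^NC_n,\qquad[x]\mapsto\big(\mathrm{Li}^{\mathcal M}_n(x)\big)_n,$$
*is surjective.*

*Proof.* Regard $\operatorname{Sym}^jV$ as the symmetric tensors in $V^{\otimes j}$. For $n\ge3$, the cobracket gives a map $\partial:C_n\to\mathcal L_{n-1}\otimes V$. Consider the components of the identity $\delta^2=0$.

- The component in $\Lambda^2\mathcal L_{\ge2}\otimes V$ shows that $\partial C_n\subset C_{n-1}\otimes V$.
- For $n\ge4$, the component in $\mathcal L_{n-2}\otimes\Lambda^2V$ shows that $\partial^2C_n\subset C_{n-2}\otimes\operatorname{Sym}^2V$.
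- For $n=3$, the identity says that $(\delta\otimes1)\partial C_3\subset\Lambda^2V\otimes V$ maps to zero in $\Lambda^3V$.

We therefore have iterates $\partial^{n-j}:C_n\to C_j\otimes\operatorname{Sym}^{n-j}V$ for $2\le j\le n$. Moreover, $(\delta\otimes1)\partial^{n-2}$ takes values in
$$Z_n=\ker\big(\Lambda^2V\otimes\operatorname{Sym}^{n-2}V\to\Lambda^3V\otimes\operatorname{Sym}^{n-3}V\big),$$
where $Z_2=\Lambda^2V$. By exactness of the Koszul complex, $Z_n$ is spanned by the tensors $(x\wedge y)\otimes x^{\otimes(n-2)}$ with $x,y\in V$.

The maps $(\delta\otimes1)\partial^{n-2}$ and $(p_j\otimes1)\partial^{n-j}$ together define an $\mathbb R$-linear map
$$\Psi_n:C_n\otimes\mathbb R\to\mathcal W_n:=(Z_n\otimes\mathbb R)\oplus\bigoplus_{j=2}^n\bigoplus_{\sigma\in\Sigma_j}\operatorname{Sym}^{n-j}V_{\mathbb R}.$$
This map is injective. Suppose $\Psi_n\xi=0$. By (M1), vanishing of the first component puts $\partial^{n-2}\xi$ in $K_3(F)\otimes\operatorname{Sym}^{n-2}V_{\mathbb R}$. By (M3) and (M4), vanishing of the components with $j=2$ then gives $\partial^{n-2}\xi=0$. If $n\geq3$, this puts $\partial^{n-3}\xi$ in $K_5(F)\otimes\operatorname{Sym}^{n-3}V_{\mathbb R}$, and the components with $j=3$ show that it vanishes. Continuing, we reach $\xi=0$.

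By (M2) and (M3),
$$\Psi_n\mathrm{Li}^{\mathcal M}_n(x)=\Big((x\wedge(1-x))\otimes x^{\otimes(n-2)},\ \big(P_j(\sigma x)\,x^{\otimes(n-j)}\big)_{j,\sigma}\Big).$$
Suppose that a linear functional on $\bigoplus_{n=2}^N\mathcal W_n$, with components $\mu_n$ and $\mu_{n,j,\sigma}$, kills the image of every $[x]$. Then
$$T_0(x,1-x)+\sum_{j,\sigma}P_j(\sigma x)\,T_{j,\sigma}(x)=0\qquad(x\in F^\flat),$$
where
$$T_0(x,y)=\sum_n\mu_n\big((x\wedge y)\otimes x^{\otimes(n-2)}\big),\qquad T_{j,\sigma}(x)=\sum_{n\geq j}\mu_{n,j,\sigma}\big(x^{\otimes(n-j)}\big).$$
By Lemma 2 and Theorem C, all these polynomials vanish. Taking homogeneous parts shows that the functional is zero.

Thus the composite $\mathbb R[F^\flat]\to\bigoplus C_n\otimes\mathbb R\to\bigoplus\mathcal W_n$ is surjective. Its second map is injective, so its first map is surjective. Surjectivity descends to $\mathbb Q$. ∎

**Proof of Theorem A.** We show by induction that $\mathcal R_n$ is the kernel of $\mathrm{Li}^{\mathcal M}_n:\mathbb Q[F^\flat]\to\mathcal L_n$. By (M2), and the inductive hypothesis if $n\geq3$, the space $\mathcal A_n$ is the preimage of $\ker(\delta|\mathcal L_n)=K_{2n-1}(F)_{\mathbb Q}$. The map $p_n$ is injective on this kernel, which gives the assertion.

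Proposition 3 now shows that $B_n\cong C_n$. Since $\ker(\delta|\mathcal L_n)\subset C_n$, this isomorphism restricts to $\mathcal A_n/\mathcal R_n\cong K_{2n-1}(F)_{\mathbb Q}$. The formula for $\zeta_F(n)$ follows from (M3) and (M4). ∎

### 4.3. Proof of Theorem B

Let $\overline\Delta^{[r]}:\overline{\mathcal H}_+\to\overline{\mathcal H}_+^{\otimes(r+1)}$ be the iterated reduced coproduct. The spaces $\mathcal N_r=\ker\overline\Delta^{[r]}$ form the coradical filtration, and they exhaust $\overline{\mathcal H}_+$.

For $j>0$, the element $\mathrm I(a;0^j;b)=\mathrm I(a;0;b)^j/j!$ vanishes in $\overline{\mathcal H}$. Each term of an iterate of (8) distributes the letters among the tensor factors. Hence an iterated integral of positive weight with at most $r$ nonzero letters lies in $\mathcal N_r$. In particular, $\mathcal D_r\overline{\mathcal H}_+\subset\mathcal N_r$.

**Part 1.** In a connected graded commutative Hopf algebra over $\mathbb Q$, the primitive elements map isomorphically onto the kernel of the cobracket on indecomposables (Milnor–Moore; see [CRR, §2.2]). Thus $\mathcal N_1\cong\bigoplus C_n\cong B$. The elements $\mathrm{Li}^{\mathcal M}_n(x)$ lie in $\mathcal N_1$ and span it by Proposition 3.

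**Part 2.** We follow the strategy of [CGRR], using Proposition 3 in place of the extraction of square roots. By coassociativity, $\overline\Delta^{[r-1]}$ embeds $\mathcal N_r/\mathcal N_{r-1}$ in $B^{\otimes r}$.

For $a_1,\dots,a_r\in F^\flat$, put $z_i=(a_1\cdots a_i)^{-1}$ and
$$J_n(a_1,\dots,a_r)=-\mathrm I(0;z_1,\dots,z_r,0^{n-r};1)\in\mathcal D_r\overline{\mathcal H}.$$
We claim that
$$\overline\Delta^{[r-1]}J_n(a_1,\dots,a_r)=\sum_{\substack{n_1+\dots+n_r=n\\ n_i\ge2}}\mathrm{Li}^{\mathcal M}_{n_1}(a_1)\otimes\dots\otimes\mathrm{Li}^{\mathcal M}_{n_r}(a_r).\tag{9}$$
For $r=1$ this is the definition. For $r>1$, apply $\overline\Delta^{[r-2]}\otimes1$ to the reduced form of (8). In a surviving term, the left factor retains at least $r-1$ nonzero letters. Each omitted block must contain a nonzero letter and have length at least two. So there is exactly one omitted block, namely $(z_r,0^{j-1})$ with $j\ge2$.

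If this block uses all the zeros, the left factor has weight $r-1$. It is then killed by $\overline\Delta^{[r-2]}$, because $\overline{\mathcal H}_1=0$. Otherwise the term is
$$J_{n-j}(a_1,\dots,a_{r-1})\otimes\mathrm I(z_{r-1};z_r,0^{j-1};0).$$
By path composition and scaling, the second factor equals $-\mathrm I(0;z_r,0^{j-1};z_{r-1})=\mathrm{Li}^{\mathcal M}_j(a_r)$ in $\overline{\mathcal H}$. This proves (9) by induction.

Now let $b_i\in B_{n_i}$ with $\sum n_i=n$. By Proposition 3, choose $\xi_i\in\mathbb Q[F^\flat]$ with image $b_i$ in $B_{n_i}$ and image zero in every other $B_j$ with $2\le j\le n$. Extend $J_n$ multilinearly. Then (9) gives
$$\overline\Delta^{[r-1]}J_n(\xi_1,\dots,\xi_r)=b_1\otimes\dots\otimes b_r.$$
Hence $\mathcal N_r/\mathcal N_{r-1}\cong B^{\otimes r}$, and induction on $r$ gives $\mathcal D_r\overline{\mathcal H}_+=\mathcal N_r$.

Choose a graded projection $\mathrm{pr}:\overline{\mathcal H}_+\to B$ that kills products. The formula $h\mapsto\sum_r\mathrm{pr}^{\otimes r}\overline\Delta^{[r-1]}h$ defines a Hopf algebra map to the shuffle algebra on $B$. We have just shown that it is bijective on associated graded spaces, so it is an isomorphism.

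**Part 3.** Filter $\Lambda^\bullet\mathcal L$ by the number of factors in $\mathcal L_1$. The associated graded complex is $\Lambda^\bullet\overline{\mathcal L}\otimes\Lambda^\bullet V$, with the differential acting on the first factor. By Part 2, $\overline{\mathcal L}$ is cofree on $B$, so this complex has cohomology $(\mathbb Q\oplus B)\otimes\Lambda^\bullet V$. The inclusion of the subcomplex $(\mathbb Q\oplus B)\otimes\Lambda^\bullet V$ in $\Lambda^\bullet\mathcal L$ is therefore a quasi-isomorphism. Its weight $n$ part is the polylogarithmic complex, and (M1) finishes the proof. ∎

## 5. Proof of Proposition 1

Set
$$L=d^2(dm+1)+dm+1,\qquad\varepsilon=\frac1{48L},\qquad k=m+L+48(3d+4)L^2.$$
Put $Q=X^L$ and $\lambda=\log X$. Implied constants may depend on $F$, $m$, the $w_s$, $\mathbf c$ and $\Phi$. They never depend on $X$ or $\varpi_I$.

Write $\|x\|=\max_\sigma|\sigma x|$ and $\varphi(\mathfrak q)=|(\mathcal O/\mathfrak q)^\times|$. Characters of $(\mathcal O/\mathfrak q)^\times$ are extended by zero to $\mathcal O$. For a unitary character $\psi$ of $G$, let $|\psi|$ be the norm of its differential at $1$. For $T\ge1$, the set $\{|\psi|\le T\}$ has Haar measure $O(T^d)$ in $\widehat G$.

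### 5.1. Choice of the primes

We use Mitsui's prime number theorem [Mi], in the form stated in [Ka, §1.2]. There is $c_F>0$ with the following property. Fix $C>1$. Let $\mathrm N\mathfrak q\le\lambda^C$, let $r\in(\mathcal O/\mathfrak q)^\times$, and let $\mathcal C\subset F_\infty$ be an open convex set on which $\|x\|\ll X$. Then
$$\sum_{\substack{\varpi\in\mathcal C\\ \varpi\equiv r\ (\mathfrak q)}}\log\mathrm N\varpi=\frac{c_F\operatorname{vol}\mathcal C}{\varphi(\mathfrak q)}+O_C\big(X^de^{-c\sqrt\lambda}\big),$$
where $\varpi$ runs over prime elements of $\mathcal O$ and $c=c(F,C)>0$.

**Lemma 4.** *There are independent random prime elements $\varpi_s\in X\operatorname{supp}w_s$ with the following properties. Here $\mathcal P$ is the set of prime ideals generated by their possible values.*

**(a)** *Each value of $\varpi_s$ has probability $O(\lambda X^{-d})$.*

**(b)** *For fixed $C$, $\mathrm N\mathfrak q\le\lambda^C$, $r\in(\mathcal O/\mathfrak q)^\times$ and smooth $f$,*
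$$\mathbb E\big[1_{\varpi_s\equiv r\,(\mathfrak q)}f(\varpi_s/X)\big]=\frac1{\varphi(\mathfrak q)}\int fw_s\,d^\times y+O_C\big(\|f\|_{C^1}\lambda^{-C}\big).$$
*The norm is taken on a fixed compact neighbourhood of $\operatorname{supp}w_s$.*

**(c)** *Let $\mathrm N\mathfrak q\le Q$, and let $\chi$ be a character modulo $\mathfrak q$ whose conductor is divisible by a prime in $\mathcal P$. Then $\mathbb E[\chi(\varpi_s)\psi(\varpi_s)]\ll X^{-\varepsilon}$ for all $s$ and all $|\psi|\le Q^2$.*

*Proof.* Let $\nu_s$ be the probability measure on prime elements proportional to $w_s(\varpi/X)\log\mathrm N\varpi/\mathrm N\varpi$. Apply Mitsui's theorem to cubes of side $X\lambda^{-C-1}$. This gives (a) and (b) for $\nu_s$.

A prime ideal has $O(1)$ generators in $X\operatorname{supp}w_s$. By unique factorization of ideals, (a) therefore has the following consequence for bounded $j$:
$$\text{a product of }j\text{ independent such primes takes each value with probability }O(\lambda^jX^{-dj}).\tag{10}$$

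To obtain (c), we use Linnik's large sieve argument and then delete a few primes. Call a primitive character $\chi$, with conductor of norm at most $Q$, *bad for $s$* if
$$\Big|\sum_\varpi\nu_s(\varpi)\chi(\varpi)\psi_\chi(\varpi)\Big|>X^{-\varepsilon}$$
for some $\psi_\chi$ with $|\psi_\chi|\le Q^2$. Fix $s$ and such a $\psi_\chi$ for each bad $\chi$. Put $M=Q^6$. Choose $w\in C_c^\infty(G)$ with $w\ge0$ and $w=1$ on all products of $6L$ elements of $\operatorname{supp}w_s$.

For distinct bad $\chi,\chi'$, the function $\chi\overline{\chi'}$ has mean zero and is periodic modulo a positive integer at most $Q^2$. The function $w\psi_\chi\overline{\psi_{\chi'}}$ has Lipschitz constant $O(Q^2)$. Summing over period boxes gives
$$\sum_{a\in\mathcal O}w(a/M)\,(\chi\psi_\chi)(a)\,\overline{(\chi'\psi_{\chi'})(a)}\ll M^d\,\frac{Q^4}M=M^dQ^{-2}.$$
The diagonal sums are $O(M^d)$, and there are $O(Q^2)$ characters. So this Gram matrix has operator norm $O(M^d)$. It follows that
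$$\sum_{\chi\text{ bad}}\Big|\sum_ab(a)(\chi\psi_\chi)(a)\Big|^2\ll M^d\sum_a|b(a)|^2$$
whenever $b$ is supported where $w(a/M)=1$.

Let $b$ be the law of a product of $6L$ independent samples from $\nu_s$. The right side is $O(\lambda^{6L})$ by (10). Each term on the left exceeds $X^{-12L\varepsilon}=X^{-1/4}$. Hence there are $O(X^{1/4}\lambda^{6L})$ bad characters.

From every $\nu_s$, delete all primes dividing the conductor of a character that is bad for any index, and renormalize. Each conductor has $O(1)$ prime factors of norm $\gg X^d$. The deleted mass is thus $O(X^{1/4-d}\lambda^{6L+1})=O(X^{-1/2})$, so (a) and (b) persist.

A character as in (c) is induced by a primitive character that is not bad. The two agree except at primes dividing $\mathfrak q$, which have mass $O(\lambda X^{-d})$. This proves (c). ∎

Every $\mathfrak p\in\mathcal P$ has norm $\asymp X^d$, and $|\mathcal P|\ll X^d$. Because the norm ranges are disjoint, each $\mathfrak p\in\mathcal P$ belongs to exactly one index $s$. In particular, $A_1,A_2,A_3$ are pairwise coprime. For large $X$, no prime of $\mathcal P$ divides $c_1c_2c_3$.

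### 5.2. Setting up the circle method

From now on, all probabilities are conditional on a given value of $\varpi_I$. Indices outside $I$ are called *free*. Put $m_i=|I\cap S_i|$, and write $A_i=\alpha_iA_i'$, where $\alpha_i$ is the product of the $m_i$ fixed primes.

It suffices to prove (1) when $\Phi=\psi_1\otimes\psi_2\otimes\psi_3$ is a fixed unitary character. Indeed, the left side and the main term of (1) are integrals of $\Phi$ against positive measures on one fixed compact set. The case $\Phi=1$ bounds their masses uniformly, and the Stone–Weierstrass theorem then gives the general case.

Let $\mathfrak d$ be the different. Put $e(x)=\exp(2\pi i\operatorname{Tr}x)$ and $\mathbb T=F_\infty/\mathfrak d^{-1}$, with Haar probability measure. The left side of (1) is
$$H^d\int_{\mathbb T}f_1f_2f_3\,d\theta,\qquad f_i(\theta)=\mathbb E\big[\psi_i(A_i/H)\,e(\theta c_iA_i)\big].$$
By Parseval and (10),
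$$\int_{\mathbb T}|f_i|^2\ll\lambda^kX^{dm_i}H^{-d}.\tag{11}$$

The *denominator* of a torsion point $\rho\in\mathbb T$ is its annihilator $\mathfrak q\subset\mathcal O$. There are $\varphi(\mathfrak q)$ points with denominator $\mathfrak q$, and they form one orbit under $(\mathcal O/\mathfrak q)^\times$. For $a\in\mathcal O$, let $\kappa_{\mathfrak q}(a)$ be the average of $e(\rho a)$ over these points. It is multiplicative in $\mathfrak q$. For $j\geq1$,
$$\kappa_{\mathfrak p^j}(a)=\begin{cases}1&\text{if }\operatorname{ord}_{\mathfrak p}a\ge j,\\-1/\varphi(\mathfrak p)&\text{if }\operatorname{ord}_{\mathfrak p}a=j-1,\\0&\text{otherwise.}\end{cases}\tag{12}$$

For $1\le Z\le Q$, let $\mathfrak M(Z)$ be the set of points $\rho+\eta$, where the denominator of $\rho$ has norm at most $Z$ and $\|\eta\|\le Z/H$. It has measure $O(Z^{d+2}H^{-d})$. Two distinct centres differ by a torsion point of order at most $Q^2$, so they are $\gg Q^{-2}$ apart. Since $Q^3X^m/H\to0$, the representation $\rho+\eta$ is unique.

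Let $\mathfrak M_0$ be the part of $\mathfrak M(Q)$ where the denominator has no prime factor in $\mathcal P$. We will restrict the integral successively to $\mathfrak M(Q)$, to $\mathfrak M_0$, and to $\mathfrak M(Z)$ with $Z$ a power of $\lambda$.

### 5.3. Minor arcs

**Lemma 5.** *Let $1\le R\le X^{dm+1}$ and $\theta\in\mathbb T$. Then either $f_1(\theta)\ll\lambda^{k+1}R^{-1/2}$, or $\theta=\rho+\eta$ with $\|\eta\|\ll R/H$ and $qc_1\alpha_1\rho=0$ for some integer $1\le q\le R^d$.*

*Proof.* Put $\vartheta=c_1\alpha_1\theta$ and $M=X^{k-m_1}$. Split $A_1'$ into two independent products of sizes $M_1,M_2\ge X^{dm+1}$ with $M_1M_2=M$. By (10),
$$|f_1(\theta)|\ll\lambda^kM^{-d}\Big|\sum_{\|a\|\ll M_1}\ \sum_{\|b\|\ll M_2}u_av_b\,e(\vartheta ab)\Big|$$
for some $|u_a|,|v_b|\le1$, where $a,b\in\mathcal O$.

Choose a basis $\omega_1=1,\omega_2,\dots,\omega_d$ of $\mathcal O$. The numbers $t_j=\operatorname{Tr}(\vartheta\omega_j)\in\mathbb R/\mathbb Z$ are the coordinates of $\vartheta$ in $\mathbb T$. By Dirichlet's theorem, there are reduced fractions $r_j/q_j$ with $q_j\le M/R$ and $|t_j-r_j/q_j|\le R/(q_jM)$.

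Fix $j$. Freeze all coordinates of $a$ except $a_1$, and all coordinates of $b$ except $b_j$. The only mixed term in the phase is then $t_ja_1b_j$. Cauchy–Schwarz and the standard bound for sums of geometric series give
$$|f_1(\theta)|^2\ll\frac{\lambda^{2k}}M\sum_{|h|\ll M_2}\min\big(M_1,\|t_jh\|_{\mathbb R/\mathbb Z}^{-1}\big)\ll\frac{\lambda^{2k}}M\Big(\frac{M_2}{q_j}+1\Big)(M_1+q_j\lambda).$$
If some $q_j>R$, this is $O(\lambda^{2k+1}/R)$.

Otherwise $\vartheta=\rho'+\eta'$, where $q=\prod q_j\le R^d$ kills $\rho'$ and $\|\eta'\|\ll R/M$. Take $\eta=\eta'/(c_1\alpha_1)$ and $\rho=\theta-\eta$. Every conjugate of $\alpha_1$ has size $\asymp X^{m_1}$, so $\|\eta\|\ll R/H$. ∎

In the second alternative, the denominator of $\rho$ has norm $O(R^{d^2}X^{dm})=O(Q/X)$. So $\theta\in\mathfrak M(Q)$, and $\rho+\eta$ is its unique representation. Taking $R=X^{dm+1}$ and applying (11) to $f_2$ and $f_3$, we obtain
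$$H^d\int_{\mathbb T\setminus\mathfrak M(Q)}|f_1f_2f_3|\ll\lambda^{2k+1}X^{-1/2}=o(1).\tag{13}$$

### 5.4. A mean value estimate on $\mathfrak M_0$

For a function $b$ on $\mathcal O$, put
$$f_i[b](\theta)=\mathbb E\big[b(A_i)\psi_i(A_i/H)e(\theta c_iA_i)\big].$$
We claim that
$$\sup|f_i[b]|\le\|b(A_i)\|_2,\qquad\int_{\mathfrak M_0}|f_i[b]|^2\ll\lambda^kH^{-d}\|b(A_i)\|_2^2.\tag{14}$$
The first bound is clear. For the second, we show that multiplication by $\alpha_i$ is injective on $\mathfrak M_0$.

Suppose that $\rho+\eta$ and $\rho'+\eta'$ have the same image. Then $\alpha_i(\rho-\rho')$ has order at most $Q^2$ and lies within $O(QX^m/H)$ of zero, so it is zero. Since $\alpha_i$ is prime to both denominators, $\rho=\rho'$. Then $\alpha_i(\eta-\eta')$ is an element of $\mathfrak d^{-1}$ of size $o(1)$, so $\eta=\eta'$.

Substitute $\vartheta=\alpha_i\theta$, enlarge the domain to $\mathbb T$, and use Parseval. The integral in (14) is at most
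$$(\mathrm N\alpha_i)^{-1}\sum_a\mathbb P(A_i'=a)^2\,|b(\alpha_ia)|^2.$$
Now (10) and $\mathrm N\alpha_i\asymp X^{dm_i}$ give (14).

### 5.5. Denominators meeting $\mathcal P$

Let $\rho+\eta\in\mathfrak M(Q)$. Write the denominator of $\rho$ as $\mathfrak q=\mathfrak q_0\mathfrak q_1$, where $\mathfrak q_1$ is composed of primes in $\mathcal P$ and $\mathfrak q_0$ is prime to $\mathcal P$. Write $\rho=\rho_0+\rho_1$ accordingly. Then $\rho_0+\eta\in\mathfrak M_0$.

**Lemma 6.** *We have $f_i(\rho+\eta)=f_i[\kappa_{\mathfrak q_1}](\rho_0+\eta)+O(Q^{-d-3})$.*

*Proof.* The main term is the average of $f_i(r\rho+\eta)$ over $r\in(\mathcal O/\mathfrak q)^\times$ with $r\equiv1\pmod{\mathfrak q_0}$. So it suffices to bound $f_i(r\rho+\eta)-f_i(\rho+\eta)$ for each such $r$.

Partition the probability space according to the set $J$ of free indices $s\in S_i$ with $\varpi_s\mid\mathfrak q$. There are $O(1)$ possible sets $J$, and each has $|J|\le L$. Fix $J$ and the values of $\varpi_J$. Write $c_iA_i=a_0A''$, where $A''$ is the product of the remaining $l\ge k-m-L$ free variables. It suffices to prove
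$$\mathbb E\Big[1_{(A'',\mathfrak q)=1}\big(e(r\rho a_0A'')-e(\rho a_0A'')\big)\,g(A''/X^l)\Big]\ll Q^{-d-3}.\tag{15}$$
Here $g(y)=w(y)\psi_i(y)e(\beta y)$, where $\beta=\eta a_0X^l$ satisfies $\|\beta\|\ll Q$. The fixed cutoff $w\in C_c^\infty(G)$ equals $1$ at all possible values of $A''/X^l$.

Expand
$$1_{(a,\mathfrak q)=1}\,e(\rho a_0a)=\sum_{\chi\bmod\mathfrak q}b_\chi\chi(a),\qquad|b_\chi|\le1.$$
Replacing $\rho$ by $r\rho$ multiplies $b_\chi$ by $\chi(r)$. So only characters whose conductor has a prime factor dividing $\mathfrak q_1$ contribute to (15). There are at most $Q$ of them, and Lemma 4(c) applies to each.

Next write $g(y)=\int_{\widehat G}\widehat g(\psi)\psi(y)\,d\psi$. Integration by parts gives $\widehat g(\psi)\ll\min(1,(Q/|\psi|)^{3d+4})$. For each $\chi$, the range $|\psi|>Q^2$ therefore contributes $O(Q^{-d-4})$. By independence and Lemma 4(c), the range $|\psi|\le Q^2$ contributes
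$$O\big(Q^{2d}X^{-\varepsilon(k-m-L)}\big)=O(Q^{-d-4}).$$
Summing over $\chi$ proves (15). ∎

Combining Lemma 6 with (14), we obtain
$$H^d\int_{\mathfrak M(Q)\setminus\mathfrak M_0}|f_1f_2f_3|\ll Q^{-1}+\lambda^k\sum_{\mathfrak q_1\ne\mathcal O}\varphi(\mathfrak q_1)\prod_{i=1}^3\|\kappa_{\mathfrak q_1}(A_i)\|_2.\tag{16}$$
The sum is over ideals composed of primes in $\mathcal P$. By independence, the product of norms equals $\|\prod_i\kappa_{\mathfrak q_1}(A_i)\|_2$.

The $A_i$ are pairwise coprime. By (12), $\prod_i\kappa_{\mathfrak q_1}(A_i)$ therefore vanishes unless $\mathfrak q_1$ is squarefree. In that case its absolute value is $\varphi(\mathfrak q_1)^{-2}\varphi(\mathfrak q_1/\mathfrak e)^{-1}$, where $\mathfrak e=\gcd(\mathfrak q_1,A_1A_2A_3)$.

Put $t_{\mathfrak p}=\mathbb P(\mathfrak p\mid A_1A_2A_3)$, so that $\sum_{\mathfrak p}t_{\mathfrak p}=3k$. A squarefree ideal $\mathfrak e$ divides $A_1A_2A_3$ with probability at most $\prod_{\mathfrak p\mid\mathfrak e}t_{\mathfrak p}$. Indeed, events belonging to different indices are independent, and two primes belonging to one index cannot both occur. Hence
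$$\varphi(\mathfrak q_1)\Big\|\prod_i\kappa_{\mathfrak q_1}(A_i)\Big\|_2\le\prod_{\mathfrak p\mid\mathfrak q_1}\epsilon_{\mathfrak p},\qquad\epsilon_{\mathfrak p}=\frac{(t_{\mathfrak p}+\varphi(\mathfrak p)^{-2})^{1/2}}{\varphi(\mathfrak p)}.$$
By Cauchy–Schwarz, $\sum_{\mathfrak p\in\mathcal P}\epsilon_{\mathfrak p}\ll X^{-d/2}$. The sum in (16) is thus at most $\prod_{\mathfrak p}(1+\epsilon_{\mathfrak p})-1\ll X^{-d/2}$. So (16) is $o(1)$.

### 5.6. The main term

Take $R=\lambda^{4k+4}$ and $Z=R^{d^2+1}$. For large $X$ we have $\mathfrak M(Z)\subset\mathfrak M_0$.

Suppose that $\theta\in\mathfrak M_0$ satisfies the second alternative of Lemma 5. By uniqueness of the representation, the denominator of $\rho$ is prime to $\alpha_1$. It therefore divides $qc_1$, and $\theta\in\mathfrak M(Z)$. Consequently $f_1\ll\lambda^{-k-1}$ on $\mathfrak M_0\setminus\mathfrak M(Z)$. By (14) with $b=1$,
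$$H^d\int_{\mathfrak M_0\setminus\mathfrak M(Z)}|f_1f_2f_3|\ll\lambda^{-1}.\tag{17}$$

On $\mathfrak M(Z)$, write $\theta=\rho+\beta/H$, where $\rho$ has denominator $\mathfrak q$. Apply Lemma 4(b) to each free variable in turn. For every fixed $C$, this gives
$$f_i(\theta)=\kappa_{\mathfrak q}(c_i)\,\mathcal I_i(\beta)+O_C(\lambda^{-C}),\qquad\mathcal I_i(\beta)=\int\psi_i(y)h_i(y)e(\beta c_iy)\,d^\times y.$$
Take $C$ large and combine this with (13), (16) and (17). The left side of (1) equals
$$\sum_{\mathrm N\mathfrak q\le Z}\varphi(\mathfrak q)\prod_i\kappa_{\mathfrak q}(c_i)\ \cdot\int_{\|\beta\|\le Z}\mathcal I_1\mathcal I_2\mathcal I_3\,d\beta\ +\ o(1),$$
where $d\beta$ is the measure dual to $dx$.

Each $h_i$ is one of finitely many fixed functions in $C_c^\infty(G)$, translated by an element of a fixed compact set. So $\mathcal I_i$ decays rapidly, uniformly in $\varpi_I$. By Fourier inversion, the integral is $\mathfrak J+o(1)$.

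The sum is a partial sum of an Euler product, which we call $\mathfrak S(\mathbf c)$. By (12), each local factor is a finite sum, and it equals $1-\varphi(\mathfrak p)^{-2}$ when $\mathfrak p\nmid c_1c_2c_3$. The series therefore converges absolutely. By orthogonality, for any $\mathfrak p$ and all large $j$, the local factor equals
$$\mathrm N\mathfrak p^j\cdot\mathbb P\big(c_1r_1+c_2r_2+c_3r_3\equiv0\bmod\mathfrak p^j\big),$$
where the $r_i$ are independent uniform units modulo $\mathfrak p^j$. This is positive because $\mathbf c$ is soluble. Hence $\mathfrak S(\mathbf c)>0$.

This proves Proposition 1 and completes the proofs of Theorems A, B and C. ∎

## References

- [BD] A. Beilinson, P. Deligne, *Interprétation motivique de la conjecture de Zagier reliant polylogarithmes et régulateurs*, Proc. Sympos. Pure Math. 55, Part 2 (1994).
- [Bo] A. Borel, *Stable real cohomology of arithmetic groups*, Ann. Sci. ENS 7 (1974); *Cohomologie de $SL_n$ et valeurs de fonctions zêta aux points entiers*, Ann. Scuola Norm. Sup. Pisa 4 (1977).
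- [Bu] J. I. Burgos Gil, *The regulators of Beilinson and Borel*, AMS, 2002.
- [Ch] S. Charlton, *Symmetries of weight 6 multiple polylogarithms and Goncharov's Depth Conjecture*, arXiv:2405.13853.
- [CGRR] S. Charlton, H. Gangl, D. Radchenko, D. Rudenko, *On the Goncharov Depth Conjecture and polylogarithms of depth two*, arXiv:2210.11938.
- [CRR] S. Charlton, D. Radchenko, D. Rudenko, *Multiple polylogarithms and the Steinberg module*, arXiv preprint, 2025; version of February 2026.
- [DG] P. Deligne, A. Goncharov, *Groupes fondamentaux motiviques de Tate mixte*, Ann. Sci. ENS 38 (2005).
- [dJ] R. de Jeu, *Zagier's conjecture and wedge complexes in algebraic K-theory*, Compositio Math. 96 (1995).
- [Du] C. Dupont, *Progrès récents sur la conjecture de Zagier et le programme de Goncharov*, Séminaire Bourbaki 1176, arXiv:2109.01702.
- [Er] P. Erdős, *On the distribution function of additive functions*, Ann. of Math. 47 (1946).
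- [Gan] H. Gangl, *Multiple polylogarithms in weight 4*, arXiv:1609.05557.
- [Gar] H. Garland, *p-adic curvature and the cohomology of discrete subgroups of p-adic groups*, Ann. of Math. 97 (1973).
- [G1] A. Goncharov, *Geometry of configurations, polylogarithms, and motivic cohomology*, Adv. Math. 114 (1995).
- [G2] A. Goncharov, *Multiple polylogarithms and mixed Tate motives*, arXiv:math/0103059.
- [G3] A. Goncharov, *Galois symmetries of fundamental groupoids and noncommutative geometry*, Duke Math. J. 128 (2005).
- [GR] A. Goncharov, D. Rudenko, *Motivic correlators, cluster varieties and Zagier's conjecture on $\zeta_F(4)$*, arXiv:1803.08585.
- [Ha] A. Harper, *Minor arcs, mean values, and restriction theory for exponential sums over smooth numbers*, Compositio Math. 152 (2016).
- [Ka] W. Kai, *Notes on Mitsui's Prime Number Theorem with Siegel zeros*, arXiv:2209.11816.
- [KRS] A. Kupers, D. Rudenko, I. Sierra, *Mixed Tate motives over number fields*, arXiv:2608.26392.
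- [Le] M. Levine, *Tate motives and the vanishing conjectures for algebraic K-theory*, in Algebraic K-theory and algebraic topology, Kluwer, 1993.
- [MR] A. Matveiakin, D. Rudenko, *Cluster Polylogarithms I: Quadrangular Polylogarithms*, arXiv:2208.01564.
- [MPH] Hoang Ngoc Minh, M. Petitot, J. van der Hoeven, *Shuffle algebra and polylogarithms*, Discrete Math. 225 (2000).
- [Mi] T. Mitsui, *Generalized prime number theorem*, Japanese J. Math. 26 (1956).
- [Ru] D. Rudenko, *On the Goncharov depth conjecture and a formula for volumes of orthoschemes*, J. Amer. Math. Soc. 36 (2023).
- [Z] D. Zagier, *Polylogarithms, Dedekind zeta functions, and the algebraic K-theory of fields*, Progr. Math. 89 (1991).
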